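\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,framed,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate,1]{label={(\arabic*)},itemsep=0pt}

\newcommand{\vol}{\mathbf{vol}}
\newcommand{\mincut}{\mathrm{mincut}}
\newcommand{\Net}{\mathsf{Net}}
\newcommand{\Sp}{\mathsf{Sparsifier}}
\newcommand{\Tor}{\mathsf{Torso}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\DS}{\mathfrak{D}}

\title{Fully Dynamic $s$-$t$ Edge Connectivity\\ for All Subpolynomial Thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
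\maketitle

\begin{abstract}
We give a deterministic fully dynamic algorithm that decides whether two given vertices of an $n$-vertex graph are $c$-edge connected, with $c^{O(1)}n^{o(1)}$ worst case update and query time for every $c$. The time is therefore $n^{o(1)}$ for all $c=n^{o(1)}$. Such a bound was known only for $c=(\log n)^{o(1)}$ [Jin and Sun 2021], and under the OMv conjecture it is impossible for $c=n^{\delta}$ with any constant $\delta>0$.

The algorithm stores a vertex sparsifier for each cluster of an expander hierarchy that has a small boundary. The main step is to recompute such a sparsifier from those below it in $c^{O(1)}n^{o(1)}$ time, however large the cluster is.
\end{abstract}

\section{Introduction}

In the fully dynamic $s$-$t$ $c$-edge connectivity problem we are given a positive integer $c$ and must support the following operations on an undirected graph $G$ with $n$ vertices:
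\begin{enumerate}
\item $\mathsf{preprocess}(G)$: build a data structure for the initial graph;
\item $\mathsf{insert}(u,v)$ and $\mathsf{delete}(u,v)$: add or remove an edge;
\item $\mathsf{query}(s,t)$: decide whether $\lambda_G(s,t)\ge c$, where $\lambda_G(s,t)$ is the least number of edges whose removal separates $s$ from $t$.
\end{enumerate}
Time bounds are worst case unless we call them amortized.

For $c=1$ and $c=2$, polylogarithmic time is achievable with amortization~\cite{HLT01} or with randomization~\cite{KKM13,MPY26}; for $c=2$ the randomized bound is a recent result of Meierhans, Probst Gutenberg and Yeh. Without either relaxation, the best bound known to us is $n^{o(1)}$ even for $c=1$~\cite{CGL20}.

For general $c$, Chalermsook et al.~\cite{CDK21} solved the offline problem, in which all operations are known in advance. Jin and Sun~\cite{JS21} then gave a deterministic online algorithm with $n^{o(1)}$ update and query time for $c=(\log n)^{o(1)}$. To our knowledge this has remained the largest range of $c$ with subpolynomial time, even for amortized or randomized algorithms. Their running time is at least exponential in $c$. We make the dependence polynomial.

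\begin{theorem}\label{thm:main}
Let $G$ be a multigraph on $n$ vertices that has $m$ edges initially and $n^{O(1)}$ edges at all times. For every positive integer $c$ there is a deterministic fully dynamic algorithm with $(n+m)\,c^{O(1)}n^{o(1)}$ preprocessing time and $c^{O(1)}n^{o(1)}$ worst case update and query time. A query returns $\min\{\lambda_G(s,t),c\}$, and if $\lambda_G(s,t)<c$ it also returns the edges of a minimum $s$-$t$ cut.
\end{theorem}

The exponent of $c$ is an absolute constant and the $o(1)$ term does not depend on $c$. So every operation takes $n^{o(1)}$ time whenever $c=n^{o(1)}$. A reduction of a standard kind from online matrix-vector multiplication (OMv)~\cite{HKNS15} shows that this is the whole range one can expect.

\begin{theorem}\label{thm:lower}
Assume the OMv conjecture. Let $0<\delta<1$ and $\epsilon>0$ be constants and let $c=\lceil n^\delta\rceil$. No algorithm for the problem has polynomial preprocessing time, $O(c^{1/2-\epsilon})$ update time and $O(c^{1-\epsilon})$ query time. This holds for simple graphs and for amortized and randomized algorithms.
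\end{theorem}

We do not determine the best exponent of $c$. Ours is a large constant that we have not optimized. We also leave open whether $n^{o(1)}$ can be replaced by a polylogarithmic factor.

Theorem~\ref{thm:main} has a consequence for the global minimum cut value $\lambda(G)$.

\begin{corollary}\label{cor:global}
There is a deterministic algorithm that maintains $\min\{\lambda(G),c\}$, and a minimum cut whenever $\lambda(G)<c$, in total time $(n+m+k)\,c^{O(1)}n^{o(1)}$ over $k$ updates.
\end{corollary}

\subsection{Other related work}

\noindent\textbf{Global minimum cut\ \ } Thorup~\cite{Tho07} maintained minimum cuts of polylogarithmic size in $\widetilde O(\sqrt n)$ time. Update time $n^{o(1)}$ was obtained by Jin, Sun and Thorup~\cite{JST24} for cuts of size $(\log n)^{o(1)}$, and by El-Hayek, Henzinger and Li~\cite{EHL26} for cuts of size up to $2^{\Theta(\log^{3/4-\epsilon}n)}$. Corollary~\ref{cor:global} reaches all sizes $n^{o(1)}$, in amortized time. For unrestricted sizes see~\cite{KMK26}. These algorithms do not answer $s$-$t$ queries.

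\medskip\noindent\textbf{Approximate $s$-$t$ cuts\ \ } The expander hierarchy of Goranci, R\"acke, Saranurak and Tan~\cite{GRST21} approximates $\lambda_G(s,t)$ within a factor $n^{o(1)}$ in $n^{o(1)}$ time. A polylogarithmic factor is possible in $\widetilde O(n^\epsilon)$ amortized time~\cite{GHK26}.

\medskip\noindent\textbf{Vertex sparsifier\ \ } Kratsch and Wahlstr\"om~\cite{KW20} showed that the minimum cuts among $\kappa$ terminals of degree one are preserved by a graph of size $O(\kappa^3)$, computable in randomized polynomial time. Koana and Kumabe~\cite{KK26} recently derandomized their lemma. Sparsifiers for cuts of size at most $c$ are studied in~\cite{CDK21,Liu23}.

\medskip\noindent\textbf{Techniques used in this paper\ \ } Our hierarchy is a variant of the one in~\cite{GRST21}. The argument that rounds a cut along it comes from~\cite{GRST21,Li21}, and our update step adapts expander trimming~\cite{SW19,GRST21}. Replacing a part with small boundary by a small equivalent graph is the idea behind recursive understanding~\cite{KT11} and the sparsifiers of~\cite{CDK21}. Finding a local cut by exact flows on a growing subgraph goes back to~\cite{OZ14,VGM16}. The passage from batch updates to worst case bounds is that of~\cite{NSW17,JS21}.

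\medskip\noindent\textbf{Organization\ \ } Section~\ref{sec:notation} fixes notation, Section~\ref{sec:review} reviews sparsifiers, and Section~\ref{sec:overview} outlines the algorithm. Section~\ref{sec:local} gives a local minimum cut routine. Section~\ref{sec:hier} maintains the hierarchy and Section~\ref{sec:sparsifier} computes the sparsifiers. Section~\ref{sec:fully} proves Theorem~\ref{thm:main}. Section~\ref{sec:rest} proves Corollary~\ref{cor:global} and Theorem~\ref{thm:lower}.

\section{Notations}\label{sec:notation}

Graphs are undirected multigraphs without loops, and parallel edges are distinct objects. For a graph $J$ and vertex sets $S,S'$, we write $\partial_J S$ for the set of edges with exactly one endpoint in $S$, $e_J(S,S')$ for the number of edges between disjoint $S$ and $S'$, and $\vol(S)$ for the sum of the degrees in $S$. For a function $w$ on vertices, $w(S)=\sum_{v\in S}w(v)$. In the dynamic graph $G$ we write $\partial S$ for $\partial_GS$.

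Let $\bar m=n^{O(1)}$ bound $n$ plus the number of edges of $G$ at any time. We may assume that $c\le\bar m$ and that $n$ is sufficiently large. Logarithms are to base two.

\medskip\noindent\textbf{Cut functions\ \ } Let $g(S)=|\partial_JS|+y(S)$, where $y$ is any real function on the vertices. Then $g$ is submodular: $g(S\cap P)+g(S\cup P)\le g(S)+g(P)$. This gives the following fact.

\begin{fact}\label{fact:uncross}
If $P$ minimizes $g$, then $g(S\cap P)\le g(S)$ for every $S$.
\end{fact}

A minimizer of $g$ is found by one maximum flow computation, in which vertices with $y(v)<0$ are joined to the source and vertices with $y(v)>0$ to the sink.

\begin{theorem}[\cite{BCK23}]\label{thm:flow}
A maximum flow and a minimum cut in a graph with $m'$ edges and integer capacities at most $C$ can be computed deterministically in $(m')^{1+o(1)}\log C$ time.
\end{theorem}

\noindent\textbf{Expanders\ \ } For a nonnegative function $w$, the graph $J$ is \emph{$w$-expanding} if
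\[|\partial_JS|\ge\min\{w(S),w(V(J)\setminus S)\}\qquad\text{for all }S\subseteq V(J).\]
Throughout the paper $\beta=2^{-\lceil\log^{0.5}n\rceil}$ and $\phi=2^{-\lceil\log^{0.8}n\rceil}$.

\begin{theorem}[\cite{Li21}, following \cite{GRST21}]\label{thm:decomp}
Let $J$ have $m'\le\bar m$ edges and no isolated vertices. In deterministic $m'n^{o(1)}$ time one can partition $V(J)$ so that at most $(\phi/\beta)m'$ edges join different parts, and $J[Y]$ is $\omega$-expanding for every part $Y$, where $\omega(v)=\phi\deg_{J[Y]}(v)+\beta\,e_J(\{v\},V(J)\setminus Y)$.
\end{theorem}

This is Theorem~3.2 in the arXiv version of~\cite{Li21} with $r=\lceil\log^{0.1}n\rceil$. That theorem allows any $\phi\le\beta\le(\log n)^{-O(r^4)}$, takes $(m')^{1+O(1/r)}+\widetilde O(m'/\phi^2)$ time, and cuts at most $(\log n)^{O(r^4)}\phi m'$ edges. Theorems~\ref{thm:flow} and~\ref{thm:decomp} are the only results that our algorithm uses without proof.

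\section{Review of \texorpdfstring{$c$}{c}-Edge Connectivity Sparsifiers}\label{sec:review}

A \emph{network} is a connected graph $N$ with a set $T$ of \emph{terminals}, each of which has degree one and is adjacent to a non-terminal. For $T'\subseteq T$, a \emph{$T'$-cut} is a vertex set $S$ with $S\cap T=T'$, and $\mincut_N(T')$ is the least value of $|\partial_NS|$ over all $T'$-cuts.

A \emph{quotient} of $N$ is obtained by merging some groups of non-terminals and deleting the resulting loops. Every $T'$-cut of a quotient corresponds to a $T'$-cut of $N$ with the same edges, so merging never decreases $\mincut(T')$.

\begin{definition}
A quotient $N'$ of $N$ is \emph{$c$-equivalent} to $N$ if $\min\{\mincut_{N'}(T'),c\}=\min\{\mincut_N(T'),c\}$ for all $T'\subseteq T$.
\end{definition}

We use the cut covering lemma in the following form for edge cuts. Appendix~\ref{sec:cover} contains a direct proof.

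\begin{theorem}[cf.~\cite{KW20,KK26}]\label{thm:cover}
Given a network $N$ with $\kappa$ terminals, one can compute in deterministic polynomial time a quotient $N'$ with at most $37\kappa^3$ edges such that $\mincut_{N'}(T')=\mincut_N(T')$ for all $T'\subseteq T$.
\end{theorem}

Equivalent quotients can be substituted into a larger network.

\begin{lemma}\label{lem:subst}
Let $D$ be a connected set of non-terminals of $N$. Let $N_D$ be the network obtained from $N[D]$ by adding each edge of $\partial_ND$ with a new terminal as its outer endpoint. Let $N_D'$ be a $c$-equivalent quotient of $N_D$. Merging the vertices of $D$ as in $N'_D$ gives a $c$-equivalent quotient of $N$.
\end{lemma}
\begin{proof}
Fix the sides of all vertices outside $D$. This fixes the number $x$ of cut edges that have no endpoint in $D$, and it splits the terminals of $N_D$ into a set $T''$ and its complement. The best extension to $D$ costs $x+\mincut_{N_D}(T'')$ before the merge and $x+\mincut_{N_D'}(T'')$ after it. These two numbers are equal or are both at least $c$.
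\end{proof}

\section{Overview of Our Technique}\label{sec:overview}

Jin and Sun alternate expander decomposition with vertex sparsification, and they repair the sparsifier of each level after a batch of updates. The threshold $c$ enters three times. A repair enumerates local cuts, which takes time exponential in $c$. It adds $c^{O(c)}$ edges per new terminal, and these edges become updates to the next level. Finally, a repair lowers the threshold from $c^2+2c$ to $c$. Even a repair that added only $c^{O(1)}$ edges would lose that factor once per level.

\paragraph{Separating the hierarchy from the sparsifiers}
We maintain an expander hierarchy of $G$ that does not depend on $c$ or on any sparsifier. For a suitable $K=c\,n^{o(1)}$, call a cluster \emph{thin} if at most $K$ edges leave it. Only thin clusters store a sparsifier. Its terminals are the boundary edges, so by Theorem~\ref{thm:cover} it has $O(K^3)$ edges on every level. Sparsifiers are never repaired. When anything inside a thin cluster changes, we compute its sparsifier again, and this causes no further change to the hierarchy.

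\paragraph{Recomputing a sparsifier}
Take a thin cluster $X$ and replace its maximal thin subclusters by their sparsifiers. The result, the \emph{torso} of $X$, may be nearly as large as $G$. However, every cut of size less than $c$ in the torso has a side of volume less than some $Q=K^{O(1)}$.

We charge each set a penalty of about $1/Q$ per unit of volume, and find the cheapest set $U$ that contains all terminals. Because of the penalty, $U$ is small and can be found without reading the rest of the torso. The small side $S$ of a minimum terminal cut pays a penalty of less than one. Submodularity and integrality then show that $S\cap U$ is also a minimum cut. So everything outside $U$ can be merged into one vertex, and we can afford to apply Theorem~\ref{thm:cover} to what is left. One local flow problem thus replaces the enumeration of cuts.

\paragraph{Updates and queries}
A batch of $k$ updates affects $k\,n^{o(1)}$ clusters, and the hierarchy can absorb $\log^{0.1}n$ batches before it must be rebuilt. That is enough for a worst case bound. A query attaches $c$ terminals to each of $s$ and $t$ and recomputes the sparsifiers of their thin ancestors.

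\section{Local Minimum Cut Algorithm}\label{sec:local}

The following lemma is used both to update the hierarchy and to compute sparsifiers.

\begin{lemma}\label{lem:local}
Let $J$ be a graph and $0<\mu\le1$. Let $w(v)\ge\mu(1+\deg v)$ for all vertices $v$, and let $a$ be a nonnegative integer function on the vertices with sum $A$. Suppose that the support of $a$ is given, and that a value of $w$ or an entry of an adjacency list can be read in $n^{o(1)}$ time. Suppose also that $A$, $1/\mu$, the values of $w$ and their common denominator are at most $n^{O(1)}$. Then a minimizer of
\[g(P)=|\partial_JP|+w(P)-a(P)\]
can be found deterministically in $A\mu^{-3}n^{o(1)}$ time. Every minimizer $P$ has $|\partial_JP|+w(P)\le A$.
\end{lemma}

If $A=0$ the minimizer is empty, so let $A\ge1$. For a set $Z$ of explored vertices, define
\[g_Z(P)=|\{e\in\partial_JP: e\text{ has an endpoint in }Z\}|+w(P\cap Z)+\tfrac12w(P\setminus Z)-a(P).\]

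\begin{framed}
\noindent\textbf{Local Minimum Cut Algorithm}

\noindent\textbf{Input:} Access to $J$ and $w$, and the function $a$. \quad\textbf{Output:} A minimizer of $g$.
\begin{enumerate}
\item Set $Z=\emptyset$.
\item Repeat $R=\lceil3\mu^{-1}\ln(2A/\mu)\rceil$ times: find a minimizer $P_Z$ of $g_Z$ and add it to $Z$.
\item Return a set that minimizes $g$ among the subsets of $Z$.
\end{enumerate}
\end{framed}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
The last statement follows from $g(P)\le g(\emptyset)=0$. Fix a minimizer $P^*$ of $g$. We show that $P^*\subseteq Z$ after Step~(2).

Let $d_Z=g-g_Z$. Then $d_Z(P)$ is $\frac12w(P\setminus Z)$ plus the number of edges of $\partial_JP$ with no endpoint in $Z$. Hence
\[\tfrac12w(P\setminus Z)\le d_Z(P)\le\tfrac3{2\mu}w(P\setminus Z).\]
Fact~\ref{fact:uncross} gives $g_Z(P^*\cap P_Z)\le g_Z(P^*)$, and $g(P^*\cap P_Z)\ge g(P^*)$ by the choice of $P^*$. Subtracting, $d_Z(P^*\cap P_Z)\ge d_Z(P^*)$. It follows that
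\[w\big((P^*\cap P_Z)\setminus Z\big)\ge\tfrac\mu3\,w(P^*\setminus Z).\]
So each round multiplies $w(P^*\setminus Z)$ by at most $1-\mu/3$. This quantity starts at most $A$ and therefore ends at most $\mu/2$. Every vertex has weight at least $\mu$, so $P^*\subseteq Z$.

For the running time, $g_Z(P_Z)\le0$ implies $w(P_Z)\le2A$. Hence $|Z|+\vol(Z)\le2AR/\mu$ throughout. A minimizer of $g_Z$ uses only vertices of $Z$, their neighbors and the support of $a$, because any other vertex only adds to the cost. So each round, and also Step~(3), is one flow computation on a graph of size $O(AR/\mu)$. By Theorem~\ref{thm:flow} the total time is $(AR^2/\mu)\,n^{o(1)}=A\mu^{-3}n^{o(1)}$.
\end{proof}

\section{Expander Hierarchy Update Algorithm}\label{sec:hier}

\begin{definition}
A \emph{hierarchy} of $G$ is a rooted forest whose leaves are the vertices of $G$. Its nodes are called \emph{clusters}, and a cluster is also regarded as the set of leaves below it. Each cluster has an integer \emph{level}, which is $0$ for leaves and is larger for a parent than for its children.

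For a non-leaf cluster $X$, let $G_X$ be the graph whose vertices are the children of $X$ and whose edges are the edges of $G$ that join different children. Give a child $D$ the weight
\[w_X(D)=\phi\,(1+|\partial D|)+\beta\,|\partial D\cap\partial X|.\]
The cluster $X$ is \emph{$\theta$-linked} if $G_X$ is $\theta w_X$-expanding. The hierarchy is \emph{complete} if $\partial X=\emptyset$ for every root $X$.
\end{definition}

We use the following parameters.
\begin{framed}\vspace{-.5cm}
\begin{align*}
&h=\left\lceil\log(2\bar m)/\log(\beta/\phi)\right\rceil=O(\log^{0.2}n), &&\xi=\lceil\log^{0.1}n\rceil,\\
&L=(\xi+1)h=O(\log^{0.3}n), &&\theta_j=8^{-j}/4,\\
&\rho=14/(\theta_\xi\beta)=2^{O(\log^{0.5}n)}, &&K=\lceil cL\rho^L/(\theta_\xi\phi)\rceil.
\end{align*}\vspace{-.6cm}
\end{framed}
\noindent Note that $\rho^L=2^{O(\log^{0.8}n)}=n^{o(1)}$ and $K=c\,n^{o(1)}$.

A hierarchy has \emph{age $j$} if it is complete, all its levels are at most $(j+1)h$, and all its non-leaf clusters are $\theta_j$-linked. Weights are positive, so each $G_X$ is then connected. By induction each $G[X]$ is connected, and the roots are the components of $G$.

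For each cluster $D$ we store its parent, its level, its number of children and the set $\partial D$. This set is kept in two balanced search trees with their sizes, one for the edges that also leave the parent and one for the rest. The clusters containing a given vertex are found by walking up at most $L$ steps. So $G_X$ and $w_X$ can be accessed as Lemma~\ref{lem:local} requires.

\subsection{Small Cuts Inside a Cluster}

A cluster $D$ is \emph{thin} if $|\partial D|\le K$.

\begin{lemma}\label{lem:small}
Let $X$ be a non-leaf cluster in a hierarchy of age at most $\xi$. If $S\subseteq X$ and $e_G(S,X\setminus S)\le c$, then one of $S$ and $X\setminus S$ is contained in the union of at most $K$ thin proper descendants of $X$.
\end{lemma}
\begin{proof}
Let $\theta=\theta_\xi$, and let $\ell$ be the level of $X$. We build sets $S=S_0,S_1,\dots,S_\ell\subseteq X$ such that $S_i$ splits no cluster of level at most $i$ in the subtree of $X$. Put $\delta_i=e_G(S_i,X\setminus S_i)$.

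Let $Y$ be a cluster of level $i$ in this subtree. The set $S_{i-1}$ divides the children of $Y$ into two classes. Let $\calS_Y$ be a class of smaller weight $w_Y$, and move its members to the other side. Doing this for all such $Y$ gives $S_i$. The clusters of level $i$ are disjoint and $\theta$-linked, so
\[\theta\sum_Yw_Y(\calS_Y)\le\delta_{i-1}.\]
An edge that is cut by $S_i$ but not by $S_{i-1}$ lies in $\partial D\cap\partial Y$ for some $Y$ and some $D\in\calS_Y$. Therefore $\delta_i\le\delta_{i-1}+\delta_{i-1}/(\theta\beta)\le\rho\,\delta_{i-1}$. Summing over all clusters $D$ that are ever moved,
\[\sum_D(1+|\partial D|)\le\sum_{i=1}^{\ell}\frac{\delta_{i-1}}{\theta\phi}\le K.\]
So there are at most $K$ moved clusters and all are thin. Finally, $S_\ell$ is $\emptyset$ or $X$. In the first case every vertex of $S$ was moved, and in the second case every vertex of $X\setminus S$ was.
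\end{proof}

\subsection{Initialization}

\begin{lemma}\label{lem:complete}
Suppose that we are given a hierarchy, the list of its roots with nonempty boundary, and that $m'$ edges join different roots. In $m'n^{o(1)}$ time we can make it complete by adding $O(m')$ clusters on at most $h$ new top levels. All new clusters are $\frac14$-linked.
\end{lemma}
\begin{proof}
Contract each listed root to a vertex and apply Theorem~\ref{thm:decomp} to the resulting graph. Make each part a new cluster $X$ whose children are the roots in that part. For a child $D$ let $x=|\partial D\cap\partial X|$. Since $|\partial D|\ge1$ and $\phi\le\beta$,
\[w_X(D)\le2\phi|\partial D|+\beta x\le3\big(\phi(|\partial D|-x)+\beta x\big)=3\,\omega(D).\]
So $X$ is $\frac14$-linked. Repeat with the new roots that have nonempty boundary. The number of edges between roots is multiplied by at most $\phi/\beta$ in each round, so none is left after $h$ rounds.
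\end{proof}

Starting from the forest of singletons, we get a hierarchy of age $0$ in $(n+m)n^{o(1)}$ time.

\subsection{Update Algorithm}

\begin{lemma}\label{lem:update}
Given a hierarchy of $G$ of age $j<\xi$ and a batch of $k$ edge insertions and deletions, we can obtain a hierarchy of age $j+1$ for the updated graph $G'$ in $k\,n^{o(1)}$ time. The algorithm marks $k\,n^{o(1)}$ clusters as \emph{touched}. Every other cluster is an old cluster with the same vertices and the same incident edges as before.
\end{lemma}

Going up the hierarchy, we detach from each damaged cluster a few children, which become roots. We then build new levels on top. Steps (1) and (2) below only read the old hierarchy, and all notation in them refers to it.

\begin{framed}
\noindent\textbf{Hierarchy Update Algorithm}

\noindent\textbf{Input:} A hierarchy of age $j$ and a batch of updates. Let $\theta=\theta_j$.

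\noindent\textbf{Output:} A hierarchy of age $j+1$.
\begin{enumerate}
\item For each endpoint $v$ of an updated edge, mark $\{v\}$ and its ancestors as touched, and let $\Delta(\{v\})$ be the set of updated edges at $v$. Untouched clusters $D$ have $\Delta(D)=\emptyset$.
\item For each touched non-leaf cluster $X$, in order of increasing level:
\begin{enumerate}
\item Let $\Gamma_X$ be the union of $\Delta(D)$ over the children $D$ of $X$. Let $a(D)$ be the number of edges of $\Gamma_X$ with an endpoint in $D$.
\item By Lemma~\ref{lem:local} with $\mu=\theta\phi/2$, find a set $P_X$ of children that minimizes
\[g(P)=|\partial_{G_X}P|+\tfrac\theta2\,w_X(P)-2a(P).\]
\item Let $\Delta(X)$ be the symmetric difference of $\partial(\bigcup P_X)$ and the sets $\Delta(D)$ for the children $D\notin P_X$.
\end{enumerate}
\item Detach the members of each $P_X$ from $X$. Replace each stored boundary $\partial X$ by $\partial X\,\triangle\,\Delta(X)$. Discard the clusters that have become empty.
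\item Complete the hierarchy by Lemma~\ref{lem:complete}, and mark the new clusters as touched.
\end{enumerate}
\end{framed}

For an old cluster $X$, let $\partial'X$ be the boundary in $G'$ of what remains of $X$ after Step~(3). The boundary of a disjoint union is the symmetric difference of the boundaries. By induction on the level, $\Delta(X)=\partial X\,\triangle\,\partial'X$. In particular, an edge outside $\Gamma_X$ lies in the boundaries of the same children of $X$ before and after the update.

\begin{claim}\label{claim:linked}
After Step (3), every non-leaf cluster is $\theta/8$-linked.
\end{claim}
\begin{proof}
Nothing changes below an untouched cluster, so let $X$ be touched. Write $w=w_X$, $P=P_X$ and $e=e_{G_X}$. Let $\mathcal R$ be the set of children outside $P$, for now including empty ones, and let $w'$ be their new weights. For $D\in\mathcal R$ put $b(D)=a(D)+e(\{D\},P)$.

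We have $|\partial'D|\le|\partial D|+a(D)$. An edge of $\partial'D\cap\partial'X$ lies in $\Gamma_X$, or lay in $\partial D\cap\partial X$, or joined $D$ to a member of $P$. As $\phi+\beta\le1$, it follows that $w'(D)\le w(D)+b(D)$.

Take any bipartition of $\mathcal R$ and let $\calS$ be a side of smaller weight $w$. The number of edges across it after the update is at least
\[x=e(\calS,\mathcal R\setminus\calS)-a(\calS).\]
The inequality $g(P\cup\calS)\ge g(P)$ reads
\[b(\calS)\le x+\tfrac\theta2w(\calS).\]
Since $X$ was $\theta$-linked,
\[\theta w(\calS)\le e(\calS,\mathcal R\setminus\calS)+e(\calS,P)=x+b(\calS)\le2x+\tfrac\theta2w(\calS).\]
Hence $\theta w(\calS)\le4x$ and $b(\calS)\le3x$, so $\theta w'(\calS)\le7x$. This is the required expansion.

An empty child is an isolated vertex of positive weight. So it belongs to $\mathcal R$ only if it is the sole member, and then $X$ is discarded too.
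\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:update}]
By Claim~\ref{claim:linked} and Lemma~\ref{lem:complete} the result has age $j+1$. An untouched cluster contains no endpoint of an updated edge and loses no descendant, so its vertices and incident edges are unchanged.

It remains to bound the sizes and the time. The function $2a$ has sum at most $4|\Gamma_X|$. By Lemma~\ref{lem:local}, $|\partial_{G_X}P_X|\le4|\Gamma_X|$ and $w_X(P_X)\le8|\Gamma_X|/\theta$. Therefore
\begin{align}
|\Delta(X)|&\le|\Gamma_X|+|\partial_{G_X}P_X|+w_X(P_X)/\beta\le13|\Gamma_X|/(\theta\beta),\label{eq:delta}\\
\textstyle\sum_{D\in P_X}(1+|\partial'D|)&\le w_X(P_X)/\phi+2|\Gamma_X|\le10|\Gamma_X|/(\theta\phi).\label{eq:roots}
\end{align}
Let $\sigma_i$ be the sum of $|\Delta(X)|$ over the clusters of level at most $i$. Then $\sigma_0\le2k$. Each cluster has at most one parent, so (\ref{eq:delta}) gives $\sigma_i\le\rho\,\sigma_{i-1}$. Hence
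\[\sum_X|\Gamma_X|\le\sigma_L\le2k\rho^L=k\,n^{o(1)}.\]
Step~(2) takes $(1+|\Gamma_X|)n^{o(1)}$ time for each of the at most $2kL$ touched clusters $X$. In Step~(3), the record of an edge at a cluster $D$ changes only if the edge lies in $\Delta(D)$, or lies in $\Delta$ of the parent of $D$, or $D$ is detached. So this step also takes $k\,n^{o(1)}$ time.

After Step~(3), a root is either a detached cluster or an old root $X$, whose new boundary is $\Delta(X)$. By (\ref{eq:roots}), $k\,n^{o(1)}$ edges join different roots. So Step~(4) takes $k\,n^{o(1)}$ time and creates $k\,n^{o(1)}$ clusters.
\end{proof}

\section{Cluster Sparsifier Algorithm}\label{sec:sparsifier}

Fix a hierarchy of age at most $\xi$. For queries we allow up to $2c$ \emph{probes}. A probe is an extra edge with one endpoint in $V(G)$ and the other outside $V(G)$. Probes are ignored by the hierarchy and by the definition of thin clusters. Put
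\[\kappa=K+2c,\qquad q=37\kappa^3,\qquad Q=4Kq+2\kappa.\]

\begin{definition}
For a thin cluster $X$, the network $\Net(X)$ consists of $G[X]$ together with the edges of $\partial X$ and the probes at vertices of $X$, each with its own terminal as outer endpoint. It has at most $\kappa$ terminals. $\Sp(X)$ denotes a $c$-equivalent quotient of $\Net(X)$ with at most $q$ edges.
\end{definition}

A sparsifier is stored by its adjacency lists and a table that locates each terminal edge. We do not store the map from $X$ to the vertices of the sparsifier.

\begin{lemma}\label{lem:sparsifier}
Let $X$ be a thin cluster. Given access to $\Sp(D)$ for all thin proper descendants $D$ of $X$, we can compute $\Sp(X)$ deterministically in $c^{O(1)}n^{o(1)}$ time.
\end{lemma}

If $X$ is a leaf, then $\Net(X)$ is a star and is its own sparsifier. If $\Net(X)$ has no terminals, a single vertex is a sparsifier. Assume that neither is the case.

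The \emph{parts} of $X$ are its maximal thin proper descendants, together with the leaves of $X$ that lie in none of these. The parts partition $X$. Let $\Tor(X)$ be obtained from $\Net(X)$ by merging the vertices of each thin part $D$ as in $\Sp(D)$. By Lemma~\ref{lem:subst}, applied to one part at a time, $\Tor(X)$ is $c$-equivalent to $\Net(X)$.

We never construct $\Tor(X)$. Its non-terminals are the leaves that form non-thin parts and the non-terminals of the sparsifiers of thin parts. Their degrees and incident edges are already stored. To follow an edge that leaves a part, we walk up from its other endpoint in $G$ to find the part containing that endpoint, and look the edge up there. If the edge leaves $X$, or is a probe, it ends at a terminal. So each access takes $n^{o(1)}$ time.

\begin{claim}\label{claim:unbreakable}
Every cut of $\Tor(X)$ with fewer than $c$ edges has a side $S$ with $|S|+\vol(S)\le Q$.
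\end{claim}
\begin{proof}
The cut induces a cut of $G[X]$ with fewer than $c$ edges. By Lemma~\ref{lem:small}, one side of the latter is covered by at most $K$ thin proper descendants of $X$, hence by at most $K$ thin parts. Each thin part has volume at most $2q$ in $\Tor(X)$, and the terminals have volume at most $\kappa$. So the corresponding side $S$ has $\vol(S)\le2Kq+\kappa$. There are no isolated vertices, so $|S|\le\vol(S)$.
\end{proof}

\begin{framed}
\noindent\textbf{Cluster Sparsifier Algorithm}

\noindent\textbf{Input:} Access to $J=\Tor(X)$, with terminal set $T$. \quad\textbf{Output:} $\Sp(X)$.
\begin{enumerate}
\item Let $\mu=1/(Q+1)$ and $w(v)=\mu(1+\deg_Jv)$. Let $a(v)=2$ for $v\in T$ and $a(v)=0$ otherwise.
\item By Lemma~\ref{lem:local}, find a set $U$ that minimizes $g(P)=|\partial_JP|+w(P)-a(P)$.
\item Let $J'$ be obtained from $J$ by merging all vertices outside $U$.
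\item Return the quotient of $J'$ given by Theorem~\ref{thm:cover}.
\end{enumerate}
\end{framed}

\begin{proof}[Proof of Lemma~\ref{lem:sparsifier}]
Adding a missing terminal to a set changes $g$ by at most $1+2\mu-2<0$. Hence $T\subseteq U$, and $J'$ is a quotient of $J$.

We show that $J'$ is $c$-equivalent to $J$. Since merging never decreases a minimum cut, it suffices to consider $T'\subseteq T$ with $\mincut_J(T')<c$. Let $S$ be a minimum $T'$-cut. By Claim~\ref{claim:unbreakable}, after replacing $S$ and $T'$ by their complements if necessary, $w(S)\le\mu Q<1$. Fact~\ref{fact:uncross} gives $g(S\cap U)\le g(S)$. Also $a(S\cap U)=a(S)$, because $T\subseteq U$. Thus
\[|\partial_J(S\cap U)|\le|\partial_JS|+w(S)<|\partial_JS|+1.\]
Cut sizes are integers, so $S\cap U$ is a minimum $T'$-cut. All merged vertices lie outside it, so it is also a cut of $J'$. Hence $\mincut_{J'}(T')=\mincut_J(T')$. The output is therefore $c$-equivalent to $\Net(X)$, and it has at most $q$ edges.

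Step~(2) takes $\kappa Q^3n^{o(1)}$ time and gives $w(U)\le2\kappa$. So $J'$ has at most $\vol(U)\le2\kappa(Q+1)$ edges, and it is built by scanning the adjacency lists of $U$. Step~(4) takes time polynomial in the size of $J'$. Since $\kappa$ and $Q$ are both $c^{O(1)}n^{o(1)}$, the lemma follows.
\end{proof}

\section{Fully Dynamic Algorithm for \texorpdfstring{$s$-$t$ $c$}{s-t c}-Edge Connectivity}\label{sec:fully}

\subsection{Online-Batch Updates and Queries}

A \emph{data structure of age $j$} consists of a hierarchy of age $j$ and $\Sp(X)$, without probes, for every thin cluster $X$.

\begin{lemma}\label{lem:batch}
There is a bound $\Lambda=c^{O(1)}n^{o(1)}$ such that the following hold.
\begin{enumerate}
\item A data structure of age $0$ for a graph with $m$ edges can be built in $(n+m)\Lambda$ time.
\item A data structure of age $j<\xi$ can process a batch of $k$ updates in $k\Lambda$ time, and it then has age $j+1$.
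\item A data structure of age at most $\xi$ answers a query as in Theorem~\ref{thm:main} in $\Lambda$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), build the hierarchy by Lemma~\ref{lem:complete}. Then apply Lemma~\ref{lem:sparsifier} to the thin clusters in order of increasing level.

For (2), apply Lemma~\ref{lem:update}. Then apply Lemma~\ref{lem:sparsifier} to the touched thin clusters in order of increasing level. For an untouched cluster $X$, neither $|\partial X|$ nor $\Net(X)$ has changed, so its stored sparsifier, if any, is still valid.

For (3), if $s$ and $t$ lie below different roots, return $0$ and the empty cut. Otherwise let $X$ be their common root. It is a component of $G$, and it is thin. Add $c$ probes at $s$ and $c$ probes at $t$. This changes $\Net(D)$ only for the at most $2(L+1)$ clusters $D$ that contain $s$ or $t$. Recompute the sparsifiers of the thin ones in order of increasing level, in scratch memory.

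Let $T_s$ be the set of terminals attached to $s$. A $T_s$-cut of $\Net(X)$ that omits $s$ or contains $t$ cuts at least $c$ probes. Any other $T_s$-cut is an $s$-$t$ cut of $G[X]$ and cuts no probe. The cut $T_s$ itself has size $c$. Hence
\[\mincut_{\Net(X)}(T_s)=\min\{\lambda_G(s,t),c\}.\]
Compute a minimum $T_s$-cut of $\Sp(X)$ and return the smaller of its size and $c$. If the size is less than $c$, its edges are those of a minimum $T_s$-cut of $\Net(X)$, so they form a minimum $s$-$t$ cut of $G$.
\end{proof}

\subsection{From Online-Batch to Fully Dynamic}

We use the schedule of~\cite{NSW17,JS21}, with persistent memory in place of several copies of the data structure.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Store the memory of the data structure, and also the edge list of $G$, in balanced binary trees, and perform writes by path copying. Each access then costs $O(\log n)$ time. Any earlier version can be read, and can be modified without affecting other versions.

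Let $b=\lceil\bar m^{1/\xi}\rceil=n^{o(1)}$ and $d_i=b^{\xi-i}$ for $0\le i\le\xi$. Thus $d_0\ge\bar m$ and $d_\xi=1$. Let $G_\tau$ be the graph after $\tau$ updates. For every $i$ and every multiple $\tau$ of $d_i$, we compute a version $\DS_{i,\tau}$ for $G_\tau$ of age at most $i$.
\begin{enumerate}
\item $\DS_{i,0}$ is the data structure built during preprocessing.
\item For $\tau>0$, the version $\DS_{0,\tau}$ is built from scratch.
\item For $\tau>0$ and $i\ge1$, let $\tau'=\max\{0,(\lfloor\tau/d_{i-1}\rfloor-1)\,d_{i-1}\}$. The version $\DS_{i,\tau}$ is obtained from $\DS_{i-1,\tau'}$ by one batch, namely the net effect of updates $\tau'+1,\dots,\tau$.
\end{enumerate}
For $\tau>0$, the work for $\DS_{i,\tau}$ is spread evenly over updates $\tau,\dots,\tau+d_i-1$. In case (3), either $\tau'=0$ or $\tau'+d_{i-1}\le\tau$, so $\DS_{i-1,\tau'}$ is ready when it is needed. The version $\DS_{\xi,\tau}$ is ready at the end of update $\tau$, and we use it for queries until the next update.

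Building from scratch takes at most $\bar m\Lambda\le d_0\Lambda$ steps. A batch in case (3) has fewer than $2d_{i-1}=2b\,d_i$ updates. So each $i$ contributes $O(b\Lambda)$ steps per update, and the worst case update time is $O(\xi b\Lambda\log n)=c^{O(1)}n^{o(1)}$. The versions derived from $\DS_{0,\tau}$ are obsolete after update $\tau+O(d_0)$, so their memory can be reused. The preprocessing and query bounds follow from Lemma~\ref{lem:batch}.
\end{proof}

\section{Global Minimum Cut and the Lower Bound}\label{sec:rest}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
Keep a priority queue of vertex pairs with labels in $\{0,\dots,c-1\}$. The invariant is that every cut $\emptyset\ne S\subsetneq V(G)$ with $|\partial S|<c$ separates a queued pair whose label is at most $|\partial S|$.

Initially we queue, with label $0$, the $n-1$ pairs that contain one fixed vertex. An insertion does not decrease any cut, so it preserves the invariant. Deleting an edge $uv$ decreases only cuts that separate $u$ and $v$, so we queue $\{u,v\}$ with label $0$.

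After preprocessing and after each update, repeat the following. If the queue is empty, report $\lambda(G)\ge c$. Otherwise take a pair $\{u,v\}$ of least label $\ell$, and compute $x=\min\{\lambda_G(u,v),c\}$ by Theorem~\ref{thm:main}. By the invariant, $\ell\le\lambda(G)\le\lambda_G(u,v)$. If $x=\ell$, report the cut returned by the query and stop. If $x>\ell$, raise the label to $x$, or remove the pair if $x=c$. This preserves the invariant, because every cut separating $u$ and $v$ has size at least $x$.

Each queued pair is raised or removed at most $c$ times. So $k$ updates cause $O((n+k)c)$ queries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We use the following consequence of the OMv conjecture~\cite{HKNS15}. After polynomial preprocessing of a Boolean $N\times N$ matrix $B$, no algorithm with error probability at most $1/3$ computes the Boolean products $u^\top Bv$ for $N$ online pairs $(u,v)$ in total time $O(N^{3-\epsilon'})$, for any constant $\epsilon'>0$. The gadget below is the usual simulation of directed edges by undirected ones (cf.~\cite{Mad11}).

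Let $n=\lceil(N^2+1)^{1/\delta}\rceil$, so that $N^2<c=O(N^2)$. Take vertices $s,t,x_1,\dots,x_N,y_1,\dots,y_N$. For each $(i,j)$ with $B_{ij}=1$, add a path $s,y_j,x_i,t$ on three new edges. Add $s$-$t$ edges until there are $c-1$ edge-disjoint paths in all. Subdivide every edge to make the graph simple, and pad with isolated vertices up to $n$.

Given $(u,v)$, insert $sx_i$ for each $u_i=1$ and $y_jt$ for each $v_j=1$. Query $(s,t)$, and then delete these edges.

If $u_i=B_{ij}=v_j=1$, the path $s,y_j,x_i,t$ can be replaced by the two paths $s,x_i,t$ and $s,y_j,t$. So $\lambda(s,t)\ge c$. If $u^\top Bv=0$, consider the set $\{s\}\cup\{x_i:u_i=1\}\cup\{y_j:v_j=0\}$, with each subdivision vertex placed on the side of one of its neighbors. It cuts no inserted edge and cuts each of the $c-1$ paths exactly once. So $\lambda(s,t)<c$.

The $N$ pairs need $O(N^2)$ updates and $N$ queries. With the stated time bounds this takes $O(N^{3-2\epsilon})$ time, a contradiction.
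\end{proof}

\appendix
\section{Deterministic Cut Covering}\label{sec:cover}

The deterministic cut covering lemma is due to Koana and Kumabe~\cite{KK26}. For completeness we prove the form stated in Theorem~\ref{thm:cover}. The proof combines the tensor product argument of~\cite{KW20} with the Wronskian method of~\cite{GK16,CGG26,KS26}. Like~\cite{KK26}, it uses an approximate representation by subspaces where~\cite{KW20} uses a random representation by vectors.

Let $N=(V,E)$ have terminal set $T$ of size $\kappa$. If $\kappa=0$, merge all vertices. So assume $\kappa\ge1$. An edge is \emph{inner} if neither endpoint is a terminal. An inner edge is \emph{essential} if, for some $T'\subseteq T$, it is cut by every minimum $T'$-cut.

\begin{lemma}\label{lem:essential}
In deterministic polynomial time one can find at most $36\kappa^3$ inner edges that include all essential edges.
\end{lemma}

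Contracting an inner edge that is not essential preserves every value $\mincut(T')$. As long as there are more than $36\kappa^3$ inner edges, Lemma~\ref{lem:essential} identifies such an edge, and we contract it. At most $36\kappa^3+\kappa$ edges remain at the end. This proves Theorem~\ref{thm:cover}.

To prove the lemma, let $\nu=|V|+|E|$ and $d=2\nu^2$. Assign the numbers $0,\dots,\nu$ to distinct points $p_0$, $p_v$ for $v\in V$, and $p_e$ for $e\in E$. Let $\gamma(v)=\deg v+2$ for terminals and $\gamma(v)=\deg v$ otherwise. Let $\calW$ be the $\mathbb Q$-vector space of tuples $(f_v)_{v\in V}$ of rational functions in $z$ such that
\begin{enumerate}
\item $f_v$ is a linear combination of $(z-p_v)^{-i}$ for $1\le i\le\gamma(v)d$, and
\item $f_u-f_v$ vanishes to order at least $2d$ at $p_e$, for every edge $e=uv$.
\end{enumerate}
For $R\subseteq V$, let $\calW_R$ be the subspace on which $f_v=0$ for all $v\notin R$. Let $\eta(R)$ be the number of edges with an endpoint in $R$, and put
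\[\psi(R)=\gamma(R)-2\eta(R)=2|R\cap T|-|\partial_NR|.\]

\begin{claim}\label{claim:dim}
$d\,\psi(R)\le\dim\calW_R\le d\max_{S\subseteq R}\psi(S)+\nu^2$ for every $R\subseteq V$.
\end{claim}
\begin{proof}
The space $\calW_R$ is given by $2d\,\eta(R)$ linear equations in $d\,\gamma(R)$ unknowns. This proves the lower bound.

For the upper bound let $x=\dim\calW_R$. The case $x=0$ is trivial. Otherwise there is a nonzero $f\in\calW_R$ such that $\sum_vf_v$ vanishes to order at least $x-1$ at $p_0$. Let $S=\{v:f_v\ne0\}\subseteq R$ and $r=|S|$. The functions $f_v$ for $v\in S$ have distinct poles, so they are linearly independent. Hence their Wronskian
\[W=\det\big(f_v^{(i)}\big)_{0\le i<r,\ v\in S}\]
is a nonzero rational function. Its only poles are at the points $p_v$ with $v\in S$, and they have total order at most $d\,\gamma(S)+r(r-1)$. Since $W$ vanishes at infinity, it has fewer finite zeros than poles, counted with multiplicity.

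Suppose a nontrivial linear combination of these $r$ functions vanishes to order at least $y$ at a point where none of them has a pole. A column operation then shows that $W$ vanishes there to order at least $y-r+1$. This applies at $p_0$, and at $p_e$ for each of the $\eta(S)$ edges with an endpoint in $S$. So
\[(x-r)+\eta(S)(2d-r+1)<d\,\gamma(S)+r(r-1).\]
Hence $x<d\,\psi(S)+\eta(S)(r-1)+r^2\le d\,\psi(S)+\nu^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:essential}]
By Claim~\ref{claim:dim}, $\dim\calW\le2\kappa d+\nu^2\le3\kappa d$. Let $F_v\subseteq\calW^*$ be spanned by the functionals that give the coefficients of $f_v$. Orient and order the inner edges arbitrarily. For an inner edge $e=(u,v)$ define
\[F_e=F_u\otimes F_v\otimes\operatorname{span}\{(1,p_e,\dots,p_e^{\kappa-1})\}\ \subseteq\ \calW^*\otimes\calW^*\otimes\mathbb Q^{\kappa}.\]
Select $e$ if adding $F_e$ to the sum of the spaces of the earlier edges increases the dimension by at least $d^2/4$. The ambient dimension is at most $9\kappa^3d^2$, so at most $36\kappa^3$ edges are selected. The computation is linear algebra over $\mathbb Q$ on matrices of polynomial size with entries of polynomial length.

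Let $e=(u,v)$ be essential for $T'$, and let $S$ be a minimum $T'$-cut. After complementing $T'$ and $S$ if necessary, $u\in S$ and $v\notin S$. Every minimum $T'$-cut contains $u$. Otherwise its intersection with $S$ would, by submodularity, be a minimum $T'$-cut containing neither $u$ nor $v$.

Let $S'\subseteq S\setminus\{u\}$. Adding a terminal to a set increases $\psi$, and $S'\cup T'$ is a $T'$-cut that is not minimum. So $\psi(S')\le\psi(S'\cup T')\le\psi(S)-1$. By Claim~\ref{claim:dim},
\[\dim\calW_S-\dim\calW_{S\setminus\{u\}}\ge d-\nu^2=d/2.\]
The left side is the dimension of the restriction of $F_u$ to $\calW_S$. By symmetry, the restriction of $F_v$ to $\calW_{V\setminus S}$ also has dimension at least $d/2$.

Since $|\partial_NS|\le\kappa$, some polynomial of degree less than $\kappa$ vanishes at $p_{e'}$ for all $e'\in\partial_NS\setminus\{e\}$ but not at $p_e$. Its coefficients define a functional on $\mathbb Q^\kappa$. Let $\Pi$ be the tensor product of three maps: restriction to $\calW_S$, restriction to $\calW_{V\setminus S}$, and this functional. Then $\dim\Pi(F_e)\ge d^2/4$.

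Now take any other inner edge $e'=(u',v')$. If $u'\notin S$, the first map annihilates $F_{u'}$. If $v'\in S$, the second annihilates $F_{v'}$. Otherwise $e'\in\partial_NS$, and the third annihilates the last factor. So $\Pi(F_{e'})=0$ for all $e'\ne e$. Adding $F_e$ therefore increases the dimension by at least $d^2/4$, and $e$ is selected.
\end{proof}

\end{document}
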